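\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\alb}{\mathrm{alb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Zero-cycles on ball quotients and theta lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Beilinson's conjecture on zero-cycles for all cycles supported on the
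$E$-rational points of a compact congruence quotient of the complex $n$-ball,
$n\ge4$, defined by a hermitian form over a CM field $E$. Such a cycle is
rationally equivalent to zero as soon as its degree and its Albanese class
vanish. The proof combines: (1) the modularity of special cycles in Chow groups,
due to Liu and Raum; (2) Mok's base change and the relation between poles of
$L$-functions and theta lifts; (3) Howe duality and the structure of the
oscillator representation.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{}
On a smooth projective curve, Abel's theorem says that a divisor class is
determined by its degree and its image in the Jacobian. For zero-cycles on a
complex variety $X$ of higher dimension, the corresponding statement about the
Albanese variety is false. Mumford \cite{Mu} and Roitman showed that the kernel
of the Albanese map is infinite dimensional whenever $X$ has a nonzero
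holomorphic form of degree at least two. Their argument needs transcendental
points. Beilinson \cite{Be} and Bloch conjectured that Abel's theorem survives
when both $X$ and the cycle are defined over $\overline\Q$.

\subsection{}
The conjecture asks for rational equivalences, and there are few ways of
producing them. Gazaki and Love \cite{GL} found some of the predicted relations
among rational points on products of elliptic curves. Qiu \cite{Qi} proved the
predicted vanishing of the Faber--Pandharipande cycle on the square of a Shimura
curve. For ball quotients, much is known in cohomology through the work of
Bergeron, Millson and Moeglin \cite{BMM}. The Albanese variety was described by
Liu \cite{Liu2}, and Li and Liu \cite{LL} proved that certain special cycles are
nonzero in Chow groups. We know of no earlier result that determines the
relations among CM points on a ball quotient in these dimensions.

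\subsection{}
Let $X=\Gamma\backslash\D$ be a compact congruence quotient of the $n$-ball,
attached to a hermitian space $V$ over a CM field $E$. The negative lines of $V$
defined over $E$ give a dense set of algebraic points of $X$, which we call
\emph{special}. We show (Theorem \ref{T:main}) that \emph{for $n\ge4$, a
zero-cycle supported on special points is rationally equivalent to zero if and
only if its degree and its Albanese class are zero}. The points are taken
individually, not in Galois orbits, and the Albanese variety may be nonzero.
There are three steps.
\begin{enumerate}
\item[1.] On every special subvariety of positive dimension, the top power of
the canonical class gives the same point of $\CH_0(X)_\Q$, after scaling to degree
one (Theorem \ref{T:hodge}, valid for $n\ge2$). Consequently the special
zero-cycles of degree zero are the Fourier coefficients of cusp forms on
$\U(n,n)$.
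\item[2.] Locally these cusp forms are theta lifts from spaces that do not come
from any global hermitian space. This leaves only one shape for their Arthur
parameters.
\item[3.] The remaining pieces of the Chow group are irreducible and pairwise
non-isomorphic Hecke modules. By restricting to Shimura curves we show that the
Albanese map is nonzero on each of them.
\end{enumerate}
The use of incoherent collections of local spaces goes back to Kudla and Rallis
\cite{KR}. The passage from a large block in an Arthur parameter to a theta lift
is the method of \cite{BMM}; in Step 2 we also use it to show that certain forms
do not exist.

\subsection{}
The proofs occupy sections \ref{S:ball} to \ref{S:main}. The results that we
quote are stated in sections \ref{S:special} to \ref{S:osc}. Among them are
Raum's recent convergence theorem \cite{Ra} and Mok's base change \cite{Mo}. The
latter rests, like Arthur's work, on the stabilized twisted trace formula and so
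on the twisted weighted fundamental lemma. It is not needed for Step 1. We prove
nothing about algebraic points that are not special, and Step 2 does not cover
$n=2,3$.

\section{Ball quotients}
\label{S:ball}
\subsection{}
Let $F\ne\Q$ be a totally real field with adeles $\A=F_\infty\times\A_f$, and let
$E/F$ be a CM extension with quadratic character $\eta$. Let $V$ be a hermitian
space over $E$ of dimension $m=n+1$. We assume that it has signature $(n,1)$ at
one real place $\tau_1$ and is positive definite at the others. Put $G=\U(V)$,
and let $\D=\D(V)$ be the ball of negative lines at $\tau_1$. If
$\Gamma\subset G(F)$ is a torsion-free congruence subgroup, then
$X=\Gamma\backslash\D$ is a smooth projective variety. We write $\lambda$ for the
first Chern class of the tautological line bundle. The canonical class is
$m\lambda$ in $\CH^1(X)_\Q$.

\subsection{}
The letter $z$ always denotes an $E$-line in $V$ that is negative at $\tau_1$.
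Its image in $X$ is a \emph{special point}. The complement $Y=z^\perp$ is totally
positive of dimension $n$, and the stabilizer of $z$ is $G_z=\U(z)\times\U(Y)$.
For a totally definite space $A$ we put
$[\U(A)]=\U(A)(F)\backslash\U(A)(\A_f)$. This is compact, and the locally constant
functions on it are the automorphic forms that are trivial at infinity.

\section{Adelic formulation}
\subsection{}
For a neat compact open subgroup $K\subset G(\A_f)$ let
\[
\Sh_K=G(F)\backslash\D\times G(\A_f)/K,\qquad
\CH^r=\varinjlim_K\CH^r(\Sh_K)\otimes\C,
\]
the limit being taken under pull-back. This is a smooth $G(\A_f)$-module. For
$c\in\CH^n$, let $c^\natural$ be obtained by subtracting, on each connected
component, the multiple of $\lambda^n$ that makes the degree zero. The map
$\natural$ is equivariant, and so is the Albanese map $\alb$ on its image.

If $f\in C_c^\infty(G_z(F)\backslash G(\A_f))$ is right $K$-invariant, put
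\[
[z,f]=\sum_{g\in G_z(F)\backslash G(\A_f)/K}f(g)\,(z,g)\ \in\CH^n .
\]
This does not depend on $K$. Let $\cZ$ be the span of all $[z,f]^\natural$. For a
character $\chi$ of $[\U(1)]=[\U(z)]$, let $\cZ_\chi$ be the span of those with
$f(tg)=\chi(t)f(g)$ for $t\in\U(z)(\A_f)$. Then $\cZ=\sum_\chi\cZ_\chi$.

\begin{lem}
\label{L:galois}
If $\alb$ is injective on $\cZ_1$, then it is injective on $\cZ$.
\end{lem}
\begin{proof}
The varieties $\Sh_K$ have canonical models over $E$. By the reciprocity law,
$s\in\mathrm{Aut}(\C/E)$ sends $(z,g)$ to $(z,t_sg)$, where $s\mapsto t_s$ is a
surjection onto $[\U(1)]$ that does not depend on $z$. So $\mathrm{Aut}(\C/E)$ acts
on the $\cZ_\chi$ through distinct characters. It preserves the kernel of $\alb$,
which is therefore the sum of its intersections with the $\cZ_\chi$. Finally,
$\chi\circ\det$ is a locally constant function on $\Sh_K$ for small $K$.
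Multiplication by it preserves the kernel and carries $\cZ_1$ onto $\cZ_\chi$.
\end{proof}

\subsection{}
Fix a unitary Hecke character $\kappa$ of $E$ whose restriction to $\A^\times$ is
$\eta^m$. It defines the Weil representation $\omega$ of $H_r=\U(r,r)$ on the
Schwartz space $S_r=S(V(\A_f)^r)$. For an irreducible admissible representation
$\sigma$ of $H_r(\A_f)$, let $\cV(\sigma)$ be the space of $G(\A_f)$-smooth vectors
in $\Hom_{H_r(\A_f)}(S_r,\sigma)$. If it is nonzero, it has an irreducible
submodule that is contained in every nonzero submodule (section
\ref{SS:howe}). We call this submodule the \emph{partner} of $\sigma$.

\section{The canonical zero-cycle}
\subsection{}
Let $V'\subset V$ be a subspace of dimension $k+1\ge2$ containing a negative
line, and let $g\in G(\A_f)$. The map $x\mapsto(x,g)$ induces a finite morphism
from $(\U(V')(F)\cap gKg^{-1})\backslash\D(V')$ to $\Sh_K$. Let $o(V',g)$ be the
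push-forward of $\lambda^k$, scaled to have degree one. We begin with surfaces,
using the cycles $Z(T,\varphi)$ of section \ref{S:special}.

\begin{prop}
\label{P:surface}
If $n=2$, then $(\lambda\cdot Z(t,\varphi))^\natural=0$ for all $t$ and all
$\varphi\in S_1$.
\end{prop}
\begin{proof}
Let $\ell$ be a smooth linear form on $(\CH^2)^\natural$. Apply Theorem
\ref{T:mod} to $c\mapsto\ell((-\lambda c)^\natural)$ with $r=1$, and to
$c\mapsto\ell(c^\natural)$ with $r=2$. We obtain equivariant maps $A_\ell$ on $S_1$
and $\Phi_\ell$ on $S_2$, with values in holomorphic forms of weight $3$. We must
show that $A_\ell=0$.

The coefficients of index $0$ vanish, because $(\lambda^2)^\natural=0$. Hence
$A_\ell$ takes values in cusp forms, and $\Phi=\Phi_\ell(\varphi)$ has no constant
term along the Siegel parabolic. Let $Q$ be the Klingen parabolic, with Levi
factor $\GL_1(E)\times H_1$. For an irreducible space $\sigma$ of cusp forms of
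weight $3$, let $I(\sigma,s)$ be the representation of $H_2(\A)$ induced from
$\kappa|\cdot|^s$ and the cuspidal representation generated by $\sigma$. Each
$A\in\cV(\sigma)$ and $\varphi\in S_2$ define a section
\[
f_{A,\varphi}(h)=A\bigl((\omega(h)\varphi)(\,\cdot\,,0)\bigr),\qquad h\in H_2(\A_f),
\]
which we give the type of the Gaussian at infinity. It lies in $I(\sigma,0)$,
since $\GL_1$ acts through $\kappa|\cdot|_E^{3/2}=\kappa\delta_Q^{1/2}$. Decompose
the cusp forms orthogonally, and let $A_\ell^\sigma$ be the components of
$A_\ell$. The constant term of $\Phi$ along $Q$ is then
$\Phi_Q=\sum_\sigma f_{A^\sigma_\ell,\varphi}$.

(a) \emph{If $f\in I(\sigma,0)$ and its Eisenstein series $E(f,s)$ vanishes at
$s=0$, then $\langle f,\Phi_Q\rangle=0$.} Unfolding the truncated Eisenstein
series for large $\mathrm{Re}\,s$ gives, with suitable measures,
\[
\langle\Lambda^uE(f,s),\Phi\rangle
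=\frac{\langle f,\Phi_Q\rangle e^{su}-\langle M(s)f,\Phi_Q\rangle e^{-su}}{s},
\]
where $u$ is the truncation parameter and $M(s)$ the intertwining operator.
Both $\Lambda^uE(f,s)$ and $M(s)$ are holomorphic at $0$, and the former is
rapidly decreasing \cite[Ch.~IV]{MW}. So
$\langle f,\Phi_Q\rangle=\langle M(0)f,\Phi_Q\rangle$. But $E(f,0)=0$ gives
$M(0)f=-f$.

(b) \emph{If $\cV(\sigma)\neq0$, then $E(f_{A,\varphi},0)=0$ for all $A$ in the
partner of $\sigma$.} Let $\mathbb V$ be the collection of local spaces that is
equal to $V_v$ at finite places and positive definite at all real places. It is
incoherent, that is, it comes from no global space. For $\varphi'\in S_1$, take the
Siegel Eisenstein series on $H_3$ attached to $\varphi\otimes\overline{\varphi'}$
and the Gaussian of $\mathbb V_\infty$. By incoherence it vanishes at $s=0$
\cite[\S6]{GQT}. Restrict it to $H_2\times H_1$ and integrate against
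$y\in\sigma$, with the usual twist by $\kappa\circ\det$. By the pull-back formula
\cite[\S22]{Shi}, the result is $E(f_s,s)$, where $f_s\in I(\sigma,s)$ is a product
of local doubling integrals. The unramified ones contribute
\[
\frac{L^S(s+1,\sigma\times\kappa^{-1})}{\zeta^S_F(2s+2)\,L^S(2s+3,\eta)},
\]
which has no zero at $s=0$. The others converge absolutely near $s=0$, because
the matrix coefficients of the Weil representation of $H_1(F_v)$ attached to a
space of dimension $3$ are integrable. So the leading term of $f_s$ is a nonzero
multiple of $f_{B,\varphi}$, where $B$ is the normalized product of the maps
\[
\phi\longmapsto\int_{H_1(F_v)}\langle\phi,\omega(h)\varphi'_v\rangle\,
\sigma_v(h)y_v\,dh .
\]
Therefore $E(f_{B,\varphi},0)=0$. At real places these maps are nonzero by Schur
orthogonality. At finite places they are nonzero for suitable data, because the
local theta lift is nonzero \cite[\S11]{GQT}. Thus the maps $B$ span a nonzero
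submodule of $\cV(\sigma)$, and it contains the partner.

If some $A^\sigma_\ell$ is nonzero, then the $A^\sigma_\ell$ form a nonzero
submodule of $\cV(\sigma)$. We may then choose $\ell$ so that $A^\sigma_\ell$ is a
nonzero element of the partner, and $\varphi$ so that
$f=f_{A_\ell^\sigma,\varphi}\ne0$. By (a) and (b),
$\langle f,f\rangle=\langle f,\Phi_Q\rangle=0$, a contradiction.
\end{proof}

\begin{thm}
\label{T:hodge}
Let $n\ge2$. Then $o(V',g)=o(V,g)$ in $\CH_0(\Sh_K)_\Q$ for all $V'$ and $g$.
\end{thm}
\begin{proof}
Suppose first that $n=2$ and that $V'=P$ is a plane. The proposition concerns
the sum of the curves attached to the pairs $(P,hg)$, $h\in\U(P)(\A_f)$. By strong
approximation these are indexed, through $\det h$, by a finite quotient of
$[\U(1)]$. Let $\chi$ be a character of that quotient. Multiply the relation by
$\chi\circ\det$ at a deeper level and push forward to level $K$. Fourier
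inversion in $\chi$ then gives $o(P,g)^\natural=0$, which is the assertion.

Now let $n$ be arbitrary. Two distinct planes $P,P'$ with a common negative line
span a space of dimension three, so $o(P,g)=o(P',g)$ by the first case. Any two
planes are linked by a third, which contains a negative line from each. Hence
$o(P,g)$ does not depend on $P$.

On a ball quotient of dimension $k\ge2$, the class $\lambda$ is a combination of
special divisors. Otherwise Theorem \ref{T:mod} would produce a nonzero constant
modular form of positive weight. By induction on $k$, the class $o(V',g)$ is a
combination of classes $o(P,g)$. Comparing degrees finishes the proof.
\end{proof}

\section{The cusp forms attached to zero-cycles}
\label{S:cusp}
\subsection{}
From here to the end of section \ref{S:main} we assume $n\ge4$, and we put
$H=H_n$. By Theorem \ref{T:hodge}, $Z(T,\varphi)^\natural=0$ for every singular $T$
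of size $n$. For nonsingular $T$ this class lies in $\cZ_1$. So each smooth linear
form $\ell$ on $\cZ_1$ gives an equivariant map
\[
\Phi_\ell:\varphi\longmapsto\sum_T\ell\bigl(Z(T,\varphi)^\natural\bigr)q^T
\]
from $S_n$ to the holomorphic \emph{cusp} forms of weight $m$. Let $\cS$ be the
span of all the images. It is a semisimple $H(\A_f)$-module with finite
multiplicities.

\begin{lem}
\label{L:density}
Let $\Pi$ be an isobaric sum of unitary cuspidal representations over $E$, of
total degree at most $2$. Suppose that $1$ is a Satake parameter of $\Pi_w$ for
almost all places $w$ that are split over $F$. Then the trivial character is a
summand of $\Pi$.
\end{lem}
\begin{proof}
Suppose that $\Pi$ is cuspidal of degree $2$, with central character $\xi$. Then
$L^S(s,\Pi)$ and $\zeta^S_E(s)L^S(s,\xi)$ differ by a product over the inert
places. That product converges absolutely at $s=1$, by the bound $q_w^{1/4}$ for
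the Satake parameters on $\GL_2$. So $L^S(s,\Pi)$ has a pole, which is absurd.

Otherwise the summands are characters $a,b$; take $b=a$ if there is only one. We
have $(1-a(\varpi_w))(1-b(\varpi_w))=0$ on a set of density one. If $a$ and $b$ were
both nontrivial, the mean value of this product would be at least $1$.
\end{proof}

\begin{prop}
\label{P:param}
Every irreducible $\sigma\subset\cS$ has parameter
\[
\kappa\otimes\bigl(\mu[n]\boxplus\mu'\boxplus1[n-1]\bigr)
\]
for some unitary Hecke characters $\mu,\mu'$ with $\mu|_{\A^\times}=\eta$.
Moreover, $\sigma$ occurs for $(B,\kappa\mu)$, where $B$ is a hermitian space of
dimension $n$.
\end{prop}
\begin{proof}
By Theorem \ref{T:bc} the parameter is $\kappa\otimes(\boxplus_i\tau_i[k_i])$. As
$\sigma$ is a quotient of $S_n$, formula \eqref{E:unr} shows that
$q_w^{(n-2)/2}$ is a Satake parameter of $\boxplus_i\tau_i[k_i]$ for almost all $w$.
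Those of $\tau_i$ lie strictly between $q_w^{-1/2}$ and $q_w^{1/2}$ in absolute
value. So $1$ is a Satake parameter of some $\tau_i$ with $k_i\ge n-1$ and
$k_i\equiv n-1\pmod2$. Since $3(n-1)>2n$, these $\tau_i$ have total degree at most
$2$. By Lemma \ref{L:density} there is a summand $1[k]$ with $k\ge n-1$ and
$k\equiv n-1\pmod 2$.

Suppose that all $k_i\le k$. By Theorem \ref{T:pole}, $\sigma$ occurs for
$(B,\kappa)$, where $B$ is a global space of dimension $2n-k\le m$. At each finite
place it also occurs for $V_v$. At each real place it occurs for the positive
definite space of dimension $m$. By Theorem \ref{T:cons}, $B$ is totally positive
of dimension $m$, and $B_v\cong V_v$ for all finite $v$. Then $\det B/\det V$ fails
to be a local norm at exactly one place, namely $\tau_1$. This contradicts the
product formula.

So some $k_i$ exceeds $k$. The total degree is $2n$; hence $k=n-1$, $\tau_i=\mu$
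is a character, and $k_i$ is $n$ or $n+1$. By Theorem \ref{T:pole}, $\sigma$ occurs
for $(B,\kappa\mu)$ with $\dim B=2n-k_i$. A nonzero holomorphic cusp form has a
nonzero Fourier coefficient of rank $n$, so $\dim B\ge n$. Thus $k_i=n$. The
restriction of $\mu$ to $\A^\times$ is given by Theorem \ref{T:bc}.
\end{proof}

\subsection{}
\label{SS:rho}
Fix $z$, and a basis $x\in V^n$ of $Y=z^\perp$ with Gram matrix $T$. The basis
identifies $\U(Y)$ with the stabilizer of $T$ in the Siegel Levi subgroup of $H$.
Let $\sigma_T$ be the twisted Jacquet module of $\sigma$ for $T$, multiplied by
$\kappa^{-1}\circ\det$. It is a representation of $\U(Y)(\A_f)$.

Let $\sigma$, $\mu$ and $B$ be as in the proposition, and let $\rho_0$ be the
partner of $\sigma$ on $\U(B)(\A_f)$. The twisted Jacquet module of $S(B(\A_f)^n)$
consists of the test functions on the set of isometries $Y(\A_f)\to B(\A_f)$. So
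$\sigma_T=0$ unless $Y_v\cong B_v$ for all finite $v$, and in that case $\sigma_T$ is
a quotient of $\rho_0\otimes\mu\circ\det$. It follows that $\sigma_T\ne0$ for exactly
one $G(F)$-orbit of lines $z$, and that then
\[
\rho:=\sigma_T\cong\rho_0\otimes\mu\circ\det
\]
is irreducible. By \eqref{E:unr}, $\rho_0$ has parameter
$\mu^{-1}[n-1]\boxplus\mu^{-1}\mu'$. The base change of $\mu\circ\det$ is
$\mu^2\circ\det$, so $\rho$ has parameter $\mu[n-1]\boxplus\mu\mu'$.

Conversely, $\rho$ determines $\mu$, hence $\rho_0$, and hence $\sigma$ by Howe
duality. Thus \emph{the class of $\sigma$ and the class of the pair $(z,\rho)$
determine each other}.

\subsection{}
For an irreducible representation $\rho$ of $\U(Y)(\A_f)$, define a submodule
$\cZ(z,\rho)\subset\cZ_1$ as follows. It is spanned by the $[z,f]^\natural$ such that
$f$ is left $\U(z)(\A_f)$-invariant and every function $u\mapsto\overline{f(ug)}$
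on $[\U(Y)]$ is $\rho$-isotypic. Then $\cZ_1=\sum\cZ(z,\rho)$, where $z$ runs over
representatives of the $G(F)$-orbits. The spaces $\Theta_A(\mu,e)$ of theta
functions are defined in section \ref{S:osc}.

\begin{prop}
\label{P:embed}
Suppose that $\cZ(z,\rho)\ne0$. Then $(z,\rho)$ corresponds to some
$\sigma\subset\cS$. The representation $\rho$ is automorphic with multiplicity one
and lies in some $\Theta_Y(\mu,e)$. The smooth dual $\cZ(z,\rho)^\vee$ embeds in
$\cV(\sigma)$.
\end{prop}
\begin{proof}
For $\ell\in\cZ_1^\vee$, write $\ell([z,f]^\natural)=\int f\,\ell_z$, where $\ell_z$
is a function on $\U(z)(\A_f)\U(Y)(F)\backslash G(\A_f)$. Let
$c_T:\cS\to C^\infty([\U(Y)])$ be the $T$-th Fourier coefficient, restricted to
the stabilizer of $T$ and multiplied by $\kappa^{-1}\circ\det$. The definition of
$Z(T,\varphi)$ gives, for a suitable measure,
\[
c_T(\Phi_\ell(\varphi))(u)=\int_{\U(z)(\A_f)\backslash G(\A_f)}
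\varphi(g^{-1}x)\,\ell_z(ug)\,dg .
\]
Every test function on the domain of integration has the form
$\varphi(g^{-1}x)$. Let $p_\rho$ be the projection on the $\rho$-isotypic part. Then
$p_\rho c_T\Phi_\ell$ vanishes if and only if $\ell$ vanishes on $\cZ(z,\rho)$.

On an irreducible summand $\sigma$ of $\cS$, the map $c_T$ factors through
$\sigma_T$. So $(z,\rho)$ corresponds to some $\sigma$, and $p_\rho c_T$ kills all
summands not isomorphic to it. Lemma \ref{L:theta} gives the assertions about
$\rho$. By multiplicity one, the restriction of $p_\rho c_T$ to any copy of
$\sigma$ is a multiple of one fixed map $j:\sigma\to\rho$. Hence
$p_\rho c_T\Phi_\ell=j\circ A$ with $A\in\cV(\sigma)$. This $A$ is unique, because a
nonzero element of $\cV(\sigma)$ is surjective. The embedding is $\ell\mapsto A$.
\end{proof}

\section{Heegner points and the Albanese map}
\subsection{}
\label{SS:curve}
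Keep the notation of Proposition \ref{P:embed}, and let $\pi$ be the partner of
$\sigma$. Then $\pi^\vee$ is the unique irreducible quotient of $\cZ(z,\rho)$, and
$\pi$ has parameter $\mu[n]\boxplus\mu'$.

Choose an orthogonal decomposition $Y=L\oplus W$ with $L$ a line, and put
\[
P=z\oplus L,\qquad R=\U(z)\times\U(L)\times\U(W),\qquad M=\U(P)\times\U(W).
\]
Restrict the functions in $\rho$ to $[\U(L)]\times[\U(W)]$, and choose an
irreducible submodule $\nu\otimes\rho_W$ of the resulting space. Theta functions
are multiplicative, so $\nu\subset\Theta_L(\mu,e)$ and
$\rho_W\subset\Theta_W(\mu,e)$.

We define $[z,f]$ for $f\in C_c^\infty(R(F)\backslash G(\A_f))$ by first summing $f$
over $R(F)\backslash G_z(F)$. We claim that \emph{$\cZ(z,\rho)$ is the set of the
$[z,f]^\natural$ with $\overline f$ of type $1\otimes\nu\otimes\rho_W$ under
$R(\A_f)$}. The sum over $R(F)\backslash G_z(F)$ is adjoint to restriction. So it
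has components only for those $\rho'$ whose restriction is not orthogonal to
$\nu\otimes\rho_W$. For $\rho'=\rho$ every component is obtained, because $\rho$ is
irreducible. Suppose that $\cZ(z,\rho')\ne0$ for one of these $\rho'$. Then
$\rho'\subset\Theta_Y(\mu_1,e_1)$, and $\rho_W$ occurs in $\Theta_W(\mu_1,e_1)$. The
parameter of $\rho_W$ contains both $\mu[n-2]$ and $\mu_1[n-2]$, so $\mu_1=\mu$. By
Theorem \ref{T:cons}, $e_1/e$ is a norm. Finally $\rho'$ and $\rho$ have the same
central character, so $\rho'=\rho$. This proves the claim.

\begin{prop}
\label{P:alb}
The Albanese map is nonzero on $\cZ(z,\rho)$, and $\pi$ is a quotient of the finite
part of $\omega_V^{\mu,e}$.
\end{prop}
\begin{proof}
(a) \emph{Reduction to a curve.} Let $C$ be the tower of Shimura curves of
$\U(P)$. Let $J$ be the limit of its groups of divisor classes of degree zero on
each component, tensored with $\C$. The Hecke algebras act on the Jacobians
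through semisimple algebras. So $J$ is a semisimple $\U(P)(\A_f)$-module, whose
constituents are dual to constituents of $\mathrm H^1(C,\C)$. Let $J_\nu\subset J$
consist of the divisors $[z,f]^\natural$ on $C$ with $\overline f$ of type
$1\otimes\nu$.

Push-forward along the maps
$M(F)\backslash\D(P)\times G(\A_f)/K\to\Sh_K$ commutes with $\natural$, by Theorem
\ref{T:hodge}. So section \ref{SS:curve} gives a surjection
\[
\ind_{M(\A_f)}^{G(\A_f)}(J_\nu\otimes\overline{\rho}_W)\longrightarrow\cZ(z,\rho),
\]
where $\ind$ is compact induction. Choose an irreducible submodule
$\rho_P^\vee\subset J_\nu$ that contributes to the quotient $\pi^\vee$. By Frobenius
reciprocity,
\begin{equation}
\label{E:hom}
\Hom_{M(\A_f)}(\pi,\rho_P\otimes\rho_W)\ne0,\qquad
\Hom_{\U(L)(\A_f)}(\rho_P,\nu)\ne0 .
\end{equation}

(b) \emph{The $\rho_P$-isotypic part of $\mathrm H^1(C,\C)$ consists of theta
forms for $(\mu,e)$.} Let $\tilde\rho_P$ be an automorphic representation with
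finite part $\rho_P$ that contributes to $\mathrm H^1(C,\C)$. At almost all split
places, $\pi_v$ is a quotient of
$\omega^{\mu,e}_{V,v}=\omega^{\mu,e}_{P,v}\otimes\omega^{\mu,e}_{W,v}$, because of its
parameter. By \eqref{E:hom}, $\rho_{P,v}$ is then a quotient of
$\omega^{\mu,e}_{P,v}$, so $\mu(\varpi_w)$ is one of its Satake parameters. By Theorem
\ref{T:bc} and Lemma \ref{L:density}, $\tilde\rho_P$ has a parameter
$\mu\boxplus\mu''$. Lemma \ref{L:theta} gives $\tilde\rho_P\subset\Theta_P(\mu,e')$
for some $e'$.

At every place $v\ne\tau_1$, the character $\nu_v$ is a quotient of
$\tilde\rho_{P,v}$. At finite places this is \eqref{E:hom}; at real places both are
trivial. So $\nu_v$ is a quotient of $\omega_{L,v}^{\mu,e'}$ as well as of
$\omega_{L,v}^{\mu,e}$. By Theorem \ref{T:cons}, $e'/e$ is a local norm at all
$v\ne\tau_1$. It is therefore a global norm, and we may take $e'=e$.

Since $\rho$ is trivial at infinity, section \ref{SS:fock} applies to $(\mu,e)$. It
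shows that the harmonic one-forms arising from $\tilde\rho_P$ have the form
$\theta_P(\varphi_P)$, and that the elements of $\rho_W$ have the form
$\theta_W(\varphi_W)$. The product of two such is the restriction of the closed
one-form $\theta_V(\varphi_P\otimes\varphi_W)$. Also $\rho_W$ has multiplicity one,
by Lemma \ref{L:theta}. So the whole $\rho_P\otimes\rho_W$-isotypic part of
$\mathrm H^1(C\times[\U(W)],\C)$ is restricted from theta forms on the $\Sh_K$.

(c) \emph{Passage from one-forms to points.} Take
$0\ne y\in\rho_P^\vee\otimes\overline\rho_W$, fixed by a compact open subgroup
$K_0\subset M(\A_f)$. The $K_0$-invariants in the isotypic part just considered
form a finite dimensional space. Choose $K$ so small that $K\cap M(\A_f)\subset K_0$
and that this space is restricted from theta forms on $\Sh_K$. Let $\mathcal J$ be
the Jacobian of $C\times[\U(W)]$ at level $K\cap M(\A_f)$, and let
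$i:\mathcal J\to\Alb(\Sh_K)$ be the natural map.

Let $\epsilon\in\mathrm{End}(\mathcal J)\otimes\C$ be the Hecke idempotent that cuts
out our finite dimensional space, so that $\epsilon y=y$. Let $\epsilon'$ be the
Hecke idempotent of $\Alb(\Sh_K)$ that cuts out the constituents of
$\mathrm H^1$ which are quotients of the finite part of $\omega_V^{\mu,e}$. By
duality, $\epsilon'i\epsilon$ is injective on $\epsilon\mathrm H_1(\mathcal J,\C)$.
The algebra $\mathrm{End}(\mathcal J\times\Alb(\Sh_K))\otimes\C$ is semisimple and
acts faithfully on $\mathrm H_1$. Hence $\epsilon=i'\epsilon'i\epsilon$ for some $i'$
in it, and $\epsilon'i(y)\ne0$.

Now $i(y)$ lies in $\alb(\cZ(z,\rho))$. This proves the first assertion. It also
shows that $\cZ(z,\rho)$ has an irreducible quotient dual to one of the
constituents cut out by $\epsilon'$. That quotient must be $\pi^\vee$.
\end{proof}

\section{Irreducibility of the local lifts}
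\subsection{}
Howe duality leaves open the possibility that $\cV(\sigma)$ is larger than $\pi$.
We now exclude this. Fix a finite place and drop it from the notation. For a
smooth representation $\Sigma$ of one member of the pair $(G,H)$, let $\cT(\Sigma)$
be the space of coinvariants of that group in $\omega\otimes\Sigma$. Then $\sigma$ is
the irreducible quotient of $\cT(\pi)$, and $\cV(\sigma)=\cT(\sigma^\vee)^\vee$.

\begin{prop}
\label{P:local}
Let $\pi$ be an irreducible quotient of $\omega_V^{\mu,e}$ with unitary central
character, and suppose that it is the partner of $\sigma$. Then $\cT(\sigma^\vee)$
is irreducible.
\end{prop}
\begin{proof}
\emph{Split places.} Here $G=\GL_m$ and $H=\GL_{2n}$ act on the test functions on
$m\times2n$ matrices. After a twist we may ignore $\kappa$. The representation
$\pi=(\mu\circ\det_n)\times\mu'$ is unitary. So $\sigma$ is the irreducible induced
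representation $\pi\times1_{n-1}$, by \cite{Mi}. Thus $\cT(\sigma^\vee)$ is the space
of $\GL_m\times\GL_{n-1}$-coinvariants of $r(\omega)\otimes\pi^\vee$, where $r$ is
the normalized Jacquet functor.

Filter $r(\omega)$ by the corank $k$ of the first $m$ columns, as in \cite{Mi}. The
piece with $k=0$ is the regular representation of $\GL_m$, and it contributes an
irreducible module. For $k\ge1$ the piece is induced from a parabolic subgroup of
the factor $\GL_m\subset H$, whose block $\GL_k$ acts by $|\det|^{(k-n+1)/2}$. The
cuspidal support of this character contains $|\cdot|^{-(n-2)/2}$. The real
exponents in the support of $\pi$ are $0$ or lie in $\frac{n-1}2+\Z$. So these
pieces contribute nothing.

\emph{Non-split places.} Remove $j$ hyperbolic planes from $V$ to get $V_j$, and
consider the pair $(\U(V_j),H_{n-j})$. Let $r$ now be the Jacquet functor for the
stabilizer of an isotropic line. Call a character of $E^\times$ \emph{bad} if it is
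a real power of $|\cdot|$ on the side of $\U(V_j)$, or $\kappa$ times such a power on
the side of $H_{n-j}$. Let $r^\sharp$ be the sum of the generalized eigenspaces of
$r$ for all other characters. It is exact on modules of finite length.

Kudla's filtration \cite{Ku} of $r(\omega)$ has two steps. On the top one,
$E^\times$ acts by a bad character. The bottom one is induced from
$C_c^\infty(E^\times)$ and the Weil representation of the next smaller pair. Hence,
in either direction and up to a twist of the action of $E^\times$,
\begin{equation}
\label{E:kudla}
r^\sharp\,\cT(\Sigma)\ \text{ is a quotient of }\ \cT(r^\sharp\Sigma).
\end{equation}

Put $\pi_0=\pi$. By section \ref{SS:osc}, either $\pi_j$ is supercuspidal, or
$r(\pi_j)=\mu|\cdot|^t\otimes\pi_{j+1}$ with $t$ real and $\pi_{j+1}$ an irreducible
constituent of $\omega^{\mu,e}_{V_{j+1}}$. The character $\mu|\cdot|^t$ is not bad,
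because $\mu$ is unitary and restricts to $\eta\ne1$. We prove by descending
induction that $\sigma_j=\cT(\pi_j)$ and $\cT(\sigma_j^\vee)$ have length at most
one. If they are nonzero, both are indecomposable by Howe duality. So in each of
them, all irreducible subquotients have the same cuspidal support.

If $\pi_j$ is supercuspidal, then $\sigma_j$ is zero or irreducible
\cite[Ch.~3]{MVW}. The module $\cT(\sigma_j^\vee)$ is supercuspidal, hence
semisimple, hence zero or irreducible.

Otherwise, by Kudla's theorem on cuspidal supports \cite{Ku}, \cite[Ch.~3]{MVW},
the two supports consist of a supercuspidal representation and characters of
$E^\times$, at least one of which is not bad. Such a character is not linked to any
bad one. So it can be moved to the first position in an induced representation
containing a given subquotient. Thus $r^\sharp$ kills no irreducible subquotient.
By \eqref{E:kudla} and induction, $r^\sharp\sigma_j$ has length at most one, and so
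does $\sigma_j$. If $\sigma_j\ne0$, then $r^\sharp\sigma_j$ is a character times
$\sigma_{j+1}$. The involution of \cite[Ch.~4]{MVW} shows that
$r^\sharp(\sigma_j^\vee)$ is a character times $\sigma_{j+1}^\vee$. A second use of
\eqref{E:kudla} completes the induction.
\end{proof}

\section{Main Theorem}
\label{S:main}
\begin{thm}
\label{T:main}
Let $V$ be as in section \ref{S:ball} with $n\ge4$, let $\Gamma\subset\U(V)(F)$ be
a torsion-free congruence subgroup, and let $X=\Gamma\backslash\D$. Let $c$ be a
zero-cycle of degree zero on $X$, supported on special points. If $\alb(c)=0$,
then $c=0$ in $\CH_0(X)$. In particular, if $b_1(X)=0$, then all special points of
$X$ are rationally equivalent.
\end{thm}
\begin{proof}
Consider a nonzero $\cZ(z,\rho)$, with its $\sigma$ and $\pi$. By Propositions
\ref{P:alb} and \ref{P:local} we have $\cV(\sigma)=\pi$. So
$\cZ(z,\rho)\cong\pi^\vee$ is irreducible, by Proposition \ref{P:embed}, and $\alb$ is
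injective on it, by Proposition \ref{P:alb}.

The representation $\pi$ determines $\sigma$ by Howe duality, and $\sigma$
determines $(z,\rho)$ by section \ref{SS:rho}. Hence $\cZ_1$ is the direct sum of
the pairwise non-isomorphic irreducible modules $\cZ(z,\rho)$. The kernel of $\alb$
on $\cZ_1$ is a submodule that contains none of them, so it is zero. By Lemma
\ref{L:galois}, $\alb$ is injective on $\cZ$.

For small $K$, a component of $\Sh_K$ is a finite cover of $X$. The pull-back of $c$
lies in $\cZ$ and has trivial Albanese class, so it is torsion. Pushing forward, we
see that $c$ is torsion. By Roitman's theorem \cite{Ro}, the Albanese map is
injective on torsion, so $c=0$.
\end{proof}

\section{Special cycles}
\label{S:special}
\subsection{}
We follow \cite{Liu1}. Let $T$ be a totally positive semidefinite hermitian matrix
of size $r\le n$ and rank $t$. Choose $x\in V^r$ with Gram matrix $T$. Since $V$ is
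anisotropic, $x$ spans a totally positive subspace of dimension $t$. Let
$G_x=\U(x^\perp)$. Let $Z(x,g)$ be the push-forward to $\Sh_K$, under right
translation by $g$, of the Shimura variety of $G_x$ of level
$G_x(\A_f)\cap gKg^{-1}$. For a $K$-invariant $\varphi\in S_r$ put
\[
Z(T,\varphi)=(-\lambda)^{r-t}\cdot\!\!\sum_{g\in G_x(\A_f)\backslash G(\A_f)/K}\!\!
\varphi(g^{-1}x)\,Z(x,g)\ \in\CH^r .
\]
This does not depend on $x$ or $K$, and it is $G(\A_f)$-equivariant in $\varphi$.

\begin{thm}
\label{T:mod}
For every linear form $\ell$ on $\CH^r$, the series $\sum_T\ell(Z(T,\varphi))q^T$ is
a holomorphic automorphic form of weight $m$ on $H_r$. It depends
$H_r(\A_f)$-equivariantly on $\varphi$. At each real place it has the type of the
Gaussian of a positive definite space of dimension $m$.
\end{thm}
Liu \cite[Theorem 3.5]{Liu1} proved this for $r=1$, and for all $r$ subject to
convergence. Convergence over an arbitrary CM field is due to Raum \cite{Ra}.

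\section{Theta correspondence}
\subsection{}
For a unitary cuspidal representation $\tau$ of $\GL_d(\A_E)$, let $\tau[k]$ be the
isobaric sum of the $\tau|\cdot|^j$ with
$j=\frac{k-1}2,\frac{k-3}2,\dots,\frac{1-k}2$. The Satake parameters of $\tau$ lie
strictly between $q_w^{-1/2}$ and $q_w^{1/2}$ in absolute value, and $L^S(s,\tau)$
has no zero with $s\ge1$ \cite{JS}. An adelic representation of a unitary group
\emph{has parameter} $\Pi$ if $\Pi$ is its base change at almost all places.

\begin{thm}
\label{T:bc}
A cuspidal representation of $H_r$ has a parameter $\boxplus_i\tau_i[k_i]$. If
$\tau_i$ is a character, its restriction to $\A^\times$ is $\eta^{k_i}$
\cite[Theorem 2.5.2]{Mo}. A cohomological automorphic representation of an
anisotropic unitary group in two variables over $F$ also has a parameter of this
form \cite{La}.
\end{thm}

\subsection{}
\label{SS:howe}
Fix an additive character of $F\backslash\A$. Let $A$ and $B$ be spaces of
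dimensions $a$ and $b$, one hermitian and one skew-hermitian. A unitary Hecke
character $\beta$ with $\beta|_{\A^\times}=\eta^b$ determines a Weil representation
of $\U(A)$. An irreducible representation of $\U(A)$ \emph{occurs for} $(B,\beta)$
if it is a quotient of this Weil representation. For $\U(A)=H_r$ we use the model
$S(B^r)$. Here $g\in\U(B)$ acts by $\varphi(g^{-1}x)$, and an element $h$ of the
Siegel Levi subgroup acts by $\beta(\det h)|\det h|_E^{b/2}\varphi(xh)$.

Let $v$ be finite, and suppose that $\sigma_v$ occurs for $(B_v,\beta_v)$. Howe
duality \cite{GT}, \cite{Mi} says that the smooth part of
$\Hom_{H_r}(S(B_v^r),\sigma_v)$ has finite length and a unique irreducible
submodule $\pi_v$, which determines $\sigma_v$. If all data are unramified, its
spherical vectors form a line, and this line lies in $\pi_v$
\cite{Ho}, \cite[Ch.~5]{MVW}. Taking vectors that are spherical outside a finite
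set, we see that $\otimes_v\pi_v$ lies in every nonzero submodule of the adelic
space. For $b\le2r$ the unramified parameters are related by
\begin{equation}
\label{E:unr}
\beta^{-1}\otimes\Pi(\sigma)=\Pi(\pi)\boxplus1[2r-b].
\end{equation}

\begin{thm}
\label{T:cons}
Let $v$ be any non-split place. If an irreducible representation of
$\U(A)(F_v)$ occurs for $(B,\beta)$ and for $(B',\beta)$, and if
$\dim B+\dim B'<2a+2$, then $B$ and $B'$ differ by a sum of hyperbolic planes.
\end{thm}
This is the inequality contained in the conservation relations of Sun and Zhu
\cite{SZ}.

\begin{thm}
\label{T:pole}
Let $\sigma$ be a cuspidal representation of $\U(A)$ with parameter
$\beta[k]\boxplus(\boxplus_i\tau_i[k_i])$, where $\beta$ is a character restricting
to $\eta^{a-k}$ and all $k_i\le k$. Then, for some global space $B$ of dimension
$a-k$, the space $\sigma$ is not orthogonal to the theta functions of $(B,\beta)$.
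In particular $\sigma$ occurs for $(B,\beta)$ at every place.
\end{thm}
Indeed $L^S(s,\sigma\times\beta^{-1})$ has a pole at $s=(k+1)/2$, since none of its
factors is evaluated to the left of $1$. The conclusion is then the criterion of
Kudla and Rallis \cite{KR}, proved for unitary groups in \cite{Ic}, \cite{Ya}; see
also \cite{BMM}.

\section{The oscillator representation of a line}
\label{S:osc}
\subsection{}
\label{SS:osc}
Let $A$ be hermitian of dimension $a$, and let $\mu|_{\A^\times}=\eta$. Fix
$\delta\in E^\times$ of trace zero. For $e\in F^\times$, let $\omega_A^{\mu,e}$ be the
Weil representation of $\U(A)$ attached to $\mu$ and the skew-hermitian line
$\langle e\delta\rangle$. Let $\Theta_A(\mu,e)$ be its space of theta functions. Both
depend only on $e$ modulo norms. We use the following standard facts; see
\cite{MVW}, \cite{Liu2}.

First, $\omega^{\mu,e}_{A\oplus A'}$ restricts to
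$\omega_A^{\mu,e}\otimes\omega^{\mu,e}_{A'}$, and theta functions multiply
accordingly. Second, for each unitary character of the centre, the local module
of coinvariants is zero or irreducible. At a split place it has the form
$(\mu\circ\det_{a-1})\times\mu'$, and at an unramified place it has parameter
$\mu[a-1]\boxplus\mu'$. Third, at a non-split place the Jacquet module for an
isotropic line is $\mu|\cdot|^t\otimes\omega^{\mu,e}_{A'}$, where $t$ is real and
$A'$ is $A$ with one hyperbolic plane removed.

\begin{lem}
\label{L:theta}
Let $A$ be anisotropic with $a\ge2$. An irreducible space $\rho$ of automorphic
forms on $\U(A)$ with parameter $\mu[a-1]\boxplus\mu'$ lies in some
$\Theta_A(\mu,e)$, and it has multiplicity one.
\end{lem}
\begin{proof}
By Theorem \ref{T:pole}, every automorphic realization of $\rho$ pairs
nontrivially with some $\Theta_A(\mu,e)$. By Theorem \ref{T:cons}, the class of $e$
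is the same for all realizations. The space $\Theta_A(\mu,e)$ is semisimple, with at
most one constituent for each central character. If $\rho$ had multiplicity greater
than one, some realization would be orthogonal to that constituent. So the
multiplicity is one, and $\rho$ is that constituent.
\end{proof}

\subsection{}
\label{SS:fock}
At a real place write $\mu(t)=(t/|t|)^k$ with $k$ odd. If $A$ has signature $(p,q)$
there, then the Fock model decomposes under $\U(p)\times\U(q)$ as
\[
\bigoplus_{i,j\ge0}
\bigl((\mathrm{Sym}^i\C^p)^{\varsigma}\otimes{\det}^{(k+\varsigma)/2}\bigr)\boxtimes
\bigl((\mathrm{Sym}^j\C^q)^{-\varsigma}\otimes{\det}^{(k-\varsigma)/2}\bigr).
\]
The sign $\varsigma=\pm1$ is determined by that of $e$, and the exponent $-1$
denotes the dual. For $p\ge2$ and $q=0$, the trivial representation occurs only if
$k=-\varsigma$, and it is then spanned by the Gaussian. Assume that $k=-\varsigma$
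at all real places. For definite $A$ let $\theta_A(\varphi)$ be the theta function
formed with the Gaussian at infinity.

In signature $(p,1)$, the summand with $(i,j)=(1,0)$ is one of the two halves of
the complexified cotangent space of the ball, and no other summand is isomorphic
to either half. Together with the Gaussians at the remaining real places, it
attaches a one-form $\theta_A(\varphi)$ to each vector $\varphi$ of the finite part
of $\omega_A^{\mu,e}$. This form is holomorphic or antiholomorphic, hence closed
\cite[Ch.~VIII]{BW}. Every one-form on the Shimura variety with coefficients in
$\Theta_A(\mu,e)$ is of this kind, because its type under the maximal compact
subgroup fixes the vector in the Fock model. This is the simplest case of an
argument used in \cite{HH} and \cite{BMM}.

In coordinates, the archimedean form is $\sum_{\alpha=1}^pw_\alpha\otimes\xi_\alpha$,
where the $w_\alpha$ are Fock variables and the $\xi_\alpha$ are the matching
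cotangent vectors. Its restriction to a disc is $w_1\otimes\xi_1$. Therefore, for
$V=P\oplus W$, the form $\theta_V(\varphi_P\otimes\varphi_W)$ restricts to
$\theta_P(\varphi_P)\,\theta_W(\varphi_W)$.

\end{document}
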